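\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Larsen's alternative for quantum groups and subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $2$-supertransitive subfactor planar algebras without property (T): they are the Temperley-Lieb algebras of index at least $4$, and the planar algebras of the unitary groups. This extends Larsen's alternative to compact quantum groups. If the main character of $G\subset U_N^+$ has fourth moment $2$, then the projective version of $G$ is free, or is monoidally equivalent to $PU_N$, or has a dual with property (T). As an application, a quantum group containing an exceptional Lie group in its smallest representation is projectively either classical or free.
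\end{abstract}

\maketitle

\section*{Introduction}

A compact group can sometimes be recognized from a single integral. According to Larsen's alternative, a closed subgroup $G\subset U_N$ satisfying $\int_G|\Tr(g)|^4\,dg=2$ either contains $SU_N$, or is finite modulo scalars. This is a standard tool for computing monodromy groups, see Katz \cite{kat} and Guralnick-Tiep \cite{gti}. The proof is very short: the assumption says that $\mathfrak{sl}_N$ is irreducible under $G$, and the Lie algebra of $G$ provides an invariant subspace.

The assumption still makes sense for quantum groups and for subfactors, where the Lie algebra argument is not available. The problem is then to find what replaces the conclusion. Its background is as follows:
\begin{enumerate}
\item For the subgroups of Wang's free unitary group $U_N^+$ \cite{wan}, the fourth moment does not distinguish $U_N$ from $U_N^+$. Nor does it distinguish the half-liberated group $O_N^*$ of \cite{bsp} from $O_N^+$. When the intertwiners are spanned by pairings there is nothing in between these last two, as shown by capping in \cite{bve}, \cite{bcs}. For arbitrary intertwiners the difficulty is that the first new one can be chosen so that all its cappings vanish.

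\item For subfactors the assumption is called $2$-supertransitivity. Jones asked how supertransitive a planar algebra of index $>4$ can be without being Temperley-Lieb, see \cite[Question 3.2.3]{jo2} and \cite[Question 2]{amp}. Classification results are available when the index is small \cite{amp}, when the fusion rules are prescribed \cite{kwe}, or when a skein relation is imposed on a generating $3$-box \cite{jlr}. Bisch and Nicoara \cite{bni} recently characterized Temperley-Lieb in terms of annular multiplicities in infinitely many degrees.

\item The finite groups in Larsen's statement must be replaced by a larger class, because the deformations $SU_q(N)$ have fourth moment $2$ as well. For $N\geq3$ and $0<q<1$, Arano \cite{ara} proved that their representation categories have property (T), in the sense of Popa \cite{pop} and Popa-Vaes \cite{pva}. For the representation category of a compact group, property (T) just means that the group is finite.
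\end{enumerate}

We show here that these are the only modifications needed. Our main result, Theorem 6.3, states that a $2$-supertransitive subfactor planar algebra satisfies exactly one of the following conditions:
\begin{enumerate}
\item It has property (T).
\item It is a Temperley-Lieb algebra, of index $\geq4$.
\item It is the planar algebra of the group $U_N$, for an integer $N\geq3$.
\end{enumerate}

Nothing is assumed on the index, on the generators, or on the boxes with more than four legs. In particular, the unitary group and the integrality of $N$ come out of the proof. The theorem answers Jones's question for the planar algebras without property (T), with the optimal bound $2$. It gives no bound for those having property (T), which include the finite depth ones. For quantum groups we obtain the alternative in the abstract, and a similar one for doubly transitive quantum permutation groups. We then use the result to show that $G_2,F_4,E_6,E_7,E_8$ have no projective liberation of their own.

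The proof starts with a substitute for the Casimir operator, built from the failure of property (T). This adapts the rescaling argument which produces harmonic cocycles on groups, due to Mok, Korevaar-Schoen and Shalom, see \cite{sha}, and it relies on the annular picture of Ghosh and C. Jones \cite{gjo}. We then test positivity on the first boxes which are not Temperley-Lieb. Only two such boxes appear at a time, as in the quadratic tangles method \cite{jo2}. Annular positivity was used before for proving property (T), by C. Jones \cite{cjo} and by Vaes and Valvekens \cite{vva}. Most of the work concerns the case where the first new box has six legs. There our inequalities have a unique solution, which is the half-liberating crossing.

Sections 1-2 contain the definitions and the construction of the Casimir operator, and section 3 the inequalities. These are solved in 4-5, and the unitary group is reconstructed in 6. The applications to quantum groups are in 7-8, and section 9 lists some questions.

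\section*{0. Notation}

We denote by $P$ a subfactor planar algebra, as in \cite{jo1}, \cite{jo2}. Its loop parameter is a real number $N$, so the index is $N^2$. We write $P_k$ for either of the two spaces of boxes with $2k$ legs. A prime indicates the same construction with the opposite shading.

The legs are numbered clockwise, with $1,\ldots,k$ on top. The one-click rotation $\rho$ brings the legs $2,\ldots,k+1$ on top. The trace $\Tr$ is not normalized, and $\langle S,T\rangle=\Tr(S^*T)$. The Temperley-Lieb subalgebra is $TL$, and its generators satisfy $E_i^2=NE_i$. A simple object is an equivalence class of minimal projections, and $X$ is the object given by one string.

For $N\geq2$ we write $N=q+q^{-1}$ with $q\geq1$, and we let $f_k$ be the Jones-Wenzl projections. Their traces $d_k$ are polynomials in $N$, and we have:
$$d_0=1,\quad d_1=N,\quad Nd_k=d_{k+1}+d_{k-1},\quad d_k^2-d_{k+1}d_{k-1}=1$$
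The ratios $d_{k+1}/d_k$ decrease to $q$. We also use the following standard facts, see \cite{jo2}: adding a string to $f_{k-1}$ gives $f_k\oplus f_{k-2}$, the left and right partial traces of $f_k$ are equal to $(d_k/d_{k-1})f_{k-1}$, and $f_k\rho(f_k)=(-1)^{k-1}f_k/d_{k-1}$.

\section{Supertransitivity and property (T)}

We first recall the two notions appearing in the main statement.

\begin{definition}
$P$ is called $k$-supertransitive if $P_k=TL_k$.
\end{definition}

The examples to keep in mind come from the closed quantum subgroups $G\subset U_N^+$. If $u$ is the fundamental representation, the spaces $P^G_k=End(u\otimes\bar u\otimes u\otimes\ldots)$, with $k$ factors, form a subfactor planar algebra of parameter $N$, see \cite{ba1}. We have $P^{U_N^+}=TL$, and $P^{U_N}$ is spanned by the pairings which join odd legs to even legs. These are also the pairings of the half-liberated group $O_N^*$, see \cite{bve} and \cite[Theorem 2.4]{bcs}.

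Let $\mathcal C$ be the tensor category of projections of $P$ having both sides unshaded. Popa and Vaes \cite{pva} complete its fusion algebra into a $C^*$-algebra $C_u(\mathcal C)$, in which the class of an object $\alpha$ has norm $d(\alpha)$. The following is one of the equivalent definitions in \cite{pva}.

\begin{definition}
$P$ has property (T) if there is a nonzero projection $p\in C_u(\mathcal C)$ such that $[\alpha]p=d(\alpha)p$, for any object $\alpha$.
\end{definition}

This holds in finite depth, and in particular if $N<2$. It fails for $TL$ with $N\geq2$, and for $P^{U_N}$ with $N\geq2$, which have infinite depth and the Haagerup property \cite{pva}.

\begin{lemma}
If $P$ does not have property (T), there are numbers $0<\mu_n<N$ converging to $N$, and states $\omega_n$ on $C_u(\mathcal C)$, such that $h=[X\otimes\bar X]$ satisfies, for any $a$:
$$\omega_n(ah)=\omega_n(ha)=\mu_n^2\,\omega_n(a)$$
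\end{lemma}

\begin{proof}
The element $h$ is self-adjoint, and $N^2$ is the maximum of its spectrum. Assume that this point is isolated, with spectral projection $p$. In any representation, a unit vector $\xi$ in the range of $p$ satisfies $\langle\xi,h^k\xi\rangle=N^{2k}$. Each simple object of $\mathcal C$ appears in some $h^k$, so $\|[\alpha]\|\leq d(\alpha)$ forces $[\alpha]\xi=d(\alpha)\xi$. This gives property (T).

Thus there are spectral values $\mu_n^2<N^2$ converging to $N^2$. We extend the corresponding characters of $C^*(1,h)$ to states.
\end{proof}

We also need a description of the first boxes which are not Temperley-Lieb.

\begin{lemma}
Assume $N\geq2$ and $P\neq TL$, and let $m$ be minimal with $P_m\neq TL_m$. Let $W$ be the orthogonal complement of $TL_m$ in $P_m$.
\begin{enumerate}
\item Capping two adjacent legs of an element of $W$ gives $0$.
\item The algebra $M=f_mP_mf_m$ is equal to $\mathbb Cf_m\oplus W$.
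\item The rotation $\rho:W\to W'$ is unitary.
\end{enumerate}
\end{lemma}

\begin{proof}
A capping of an element of $W$ lies in $P_{m-1}=TL_{m-1}$, and is orthogonal to this space. This gives (1), and (2) follows. Finally, $\rho$ is unitary and preserves $TL$.
\end{proof}

\section{Marked diagrams}

A mark is a point on a string, with an arrow transverse to the string. Marks can slide along their strings, and reversing an arrow changes the sign of the diagram.

A marked box is a linear combination of $P$-labeled diagrams having one mark each, and a common nonempty boundary. For an ordinary box $T$, let $a_iT$ be obtained by marking the $i$-th leg, with a clockwise arrow. For an interval $I$ of legs we set $a_IT=\sum_{i\in I}a_iT$.

Consider now a way of assigning a number to each $P$-labeled diagram on the sphere having two unordered marks. We require isotopy invariance, and compatibility with the linear structure and the operations of $P$ inside the discs which avoid the marks. For marked boxes $a,b$, we let $\langle a,b\rangle$ be the value of $b$ glued to the mirror image $a^*$.

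\begin{definition}
Such an assignment is called a marking of $P$ if:
\begin{enumerate}
\item The forms $\langle a,b\rangle$ are positive semidefinite.

\item There is a real function $\psi$ on the simple objects, with $\psi(1)=0$, $\psi(X)=N-1/N$ and $\psi(\bar\alpha)=\psi(\alpha)$, such that for any boxes $S,T$ and any interval $I$:
$$\langle a_IS,a_IT\rangle=\langle S,C_IT\rangle$$
Here $C$ is the central box acting as $\psi(\alpha)$ on each isotypic component of type $\alpha$, and $C_I$ means that $C$ is attached to the legs in $I$.

\item A diagram has value $0$ if it contains a closed string which carries exactly one mark, and bounds an empty disc.
\end{enumerate}
\end{definition}

Here, and in the rest of this section, we assume that $X$ is simple and that $N\geq2$. We identify two marked boxes if their difference has norm $0$. By Cauchy-Schwarz, this identification can be used inside any larger diagram.

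Let $A_i$ be the identity box with a mark on its $i$-th string, pointing to the right, and let $A=\sum_iA_i$. For $T\in P_k$ and $i\leq k$ we have $a_iT=A_iT$ and $a_{2k+1-i}T=-TA_i$. By taking for $I$ the whole boundary, we obtain a conservation law:
\begin{equation}\label{cons}
AT=TA
\end{equation}

We denote by $c_k$ the diagram made of $k$ nested cups, the innermost one being marked. This is a rotation of $A_1$, so $\|c_k\|^2=N^k\psi(X)$.

The definition is modeled on the following example.

\begin{proposition}
Assume $K\subset G\subset U_N^+$, where $K$ is a connected simple compact Lie group acting irreducibly on $\mathbb C^N$. Let $h_r$ be an orthonormal basis of $i\mathfrak k$, scaled so that $\sum h_r^2=N-1/N$. Inserting $h_r$ at both marks and summing over $r$ gives a marking of $P^G$.
\end{proposition}

\begin{proof}
We insert $h_r$ when the arrow points to the shaded side, and $-h_r$ otherwise. Then $A_i$ is the action of the family $(h_r)$ on the $i$-th tensor factor. The forms are sums of Hilbert-Schmidt scalar products, which gives (1). The Casimir operator of $K$ commutes with the intertwiners of $G$, so (2) holds with $\psi(\alpha)$ equal to its normalized trace on $\alpha$. Finally, (3) follows from $\Tr(h_r)=0$.
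\end{proof}

A marking can also be constructed when no Lie group is given.

\begin{theorem}
If $P$ does not have property (T), then $P$ has a marking.
\end{theorem}

\begin{proof}
We use two results from \cite{gjo}. First, the labeled annular diagrams without legs and with unshaded boundaries form, modulo the local relations of $P$, the fusion algebra of $\mathcal C$. Second, a state on $C_u(\mathcal C)$ is nonnegative on $a^*a$, for any linear combination $a$ of annular diagrams having an unshaded inner boundary without legs, and a common outer boundary.

Take $\omega_n,\mu_n$ as in Lemma 1.3. Then $\omega_n$ evaluates the diagrams on the sphere having two ordered punctures in unshaded regions, and it defines positive forms on the boxes with one puncture. A puncture in a shaded region will stand for $\mu_n^{-1}$ times a puncture surrounded by a small loop. By Lemma 1.3, a loop around a puncture can then be removed at the cost of a factor $\mu_n$, in both shadings.

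Exchanging the two punctures replaces $\langle a,b\rangle$ by $\langle b^*,a^*\rangle$, which is again a positive form. By averaging we can therefore assume that the punctures are unordered. Let $d(\alpha)\varphi_n(\alpha)$ be the value of an $\alpha$-labeled loop separating them. Then $\varphi_n(\alpha)=\varphi_n(\bar\alpha)$ is real, $\varphi_n(1)=1$, and $\varphi_n(X)=\mu_n/N$.

We now interpret a mark as $t_n$ times the difference between a puncture at the head of the arrow and a puncture at its tail, where:
$$t_n^2=\frac{N^2-1}{2(N-\mu_n)}$$
Condition (1) is satisfied. The sum $a_IT$ is telescopic, and only the punctures at the two ends of $I$ remain. Thus (2) holds, with $\psi_n=2t_n^2(1-\varphi_n)$.

By pulling its mark to the bottom of the picture, any marked diagram can be written as $Tc_k$, with $T$ an ordinary morphism. We have $\|Tc_k\|^2\leq\|T\|^2N^k\psi_n(X)$, where $\|T\|$ is the operator norm, and this bound does not depend on $n$. By Cauchy-Schwarz, the value of each diagram with two marks is bounded in $n$, and hence so is each $\psi_n(\alpha)$.

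We can therefore pass to the limit along a free ultrafilter, and (1,2) are preserved. A marked loop as in (3) is equal to $\pm t_n(N-\mu_n)$ times a puncture. This coefficient tends to $0$, so (3) holds in the limit, once again by Cauchy-Schwarz.
\end{proof}

On the Temperley-Lieb diagrams, all the markings agree. We will need two values.

\begin{lemma}
For any marking, the following hold:
\begin{enumerate}
\item $\Tr(Cf_k)=d_k\psi_k$, where $\psi_k=(N^2-1)\frac{d}{dN}\log d_k$.
\item The number $\nu=\|f_4c_2\|^2$ is given by
$$\nu=\frac{N(N^2-1)(N^2-4)}{N^2-2}$$
and satisfies $\nu<d_4/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Definition 2.1 (3) the $A_i$ are pairwise orthogonal. So on $k$ strings we have:
\begin{equation}\label{trc}
\Tr(C)=\|A\|^2=kN^k\psi(X)=(N^2-1)\frac{d}{dN}N^k
\end{equation}
The multiplicity of $f_j$ in $k$ strings is the coefficient of the polynomial $d_j$ in $N^k$, and the result follows by induction.

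(2) Let $v_1,\ldots,v_4$ be the noncrossing pairings of four points in which the string joining $i,i+1$ modulo $4$ is marked, with the arrow pointing to the shaded side. Divided by $N^2-1$, their Gram matrix is the circulant matrix with first row $(N,1,0,1)$. Their span is invariant under $TL_4$, and on it the ranges of $E_1,E_2,E_3$ are spanned by $v_3,v_4,v_1$. Since $c_2=\pm v_2$, the number $\nu$ is the squared distance from $v_2$ to the span of the other three vectors. This is a quotient of Gram determinants:
$$\nu=(N^2-1)\,\frac{N^2(N^2-4)}{N(N^2-2)}$$
Finally, from $d_4=N^4-3N^2+1$ we get $(N^2-2)(d_4-N\nu)=3N^2-2>0$.
\end{proof}

In particular $\psi_1=N-1/N$ and $\psi_2=2N$. If $P$ is $2$-supertransitive, it follows that on two strings we have $C=2N-2E_1$.

\section{The basic inequalities}

From now on, and until Proposition 6.2, we assume that $N\geq2$, that $P\neq TL$ is $2$-supertransitive, and that $P$ has a marking. We take $m\geq3$ and $W,M$ as in Lemma 1.4. For $k<m$ the object $f_k$ is simple, so $C$ acts on it as $\psi_k$.

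Consider the numbers $\kappa_k=(\psi_k-\psi_{k-1}-\psi_1)/2$. Differentiating $Nd_{k-1}=d_k+d_{k-2}$ gives:
\begin{equation}\label{rec}
\kappa_k=\frac{d_{k-2}}{d_k}(\kappa_{k-1}+\psi_1)
\end{equation}
The first values are $\kappa_1=0$, $\kappa_2=1/N$ and $\kappa_3=N/(N^2-2)$. Since $d_{k-2}/d_k$ increases with $k$, so does $\kappa_k$. We set:
$$\kappa=\kappa_m,\qquad\gamma=\frac{d_m}{d_{m-1}},\qquad\theta=\frac{(-1)^{m-1}}{d_{m-1}},\qquad B=(1+N\kappa)\gamma$$

We regard $f_m$ as the unit of $M$, and we use the normalized trace $\tau=\Tr/d_m$. A subscript $\tau$ on a scalar product or a norm indicates the same normalization.

\begin{definition}
We use the following objects associated to $M$.
\begin{enumerate}
\item $y=(C-\psi_m)f_m/2$. This is a central self-adjoint element of $M$, and it belongs to $W$ by Lemma 2.4.

\item For a simple summand $\alpha$ of $f_m$, we let $n_\alpha$ be its multiplicity and $y_\alpha$ be the value of $y$ on it. We set $\lambda_\alpha=d(\alpha)/d_m$ and $z_\alpha=n_\alpha/\lambda_\alpha$.

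\item For $T\in M$ we set $\hat T=f_m\rho(T)=\theta\tau(T)+\rho(T-\tau(T)f_m)\in M'$, and:
$$Q(T)=B|\tau(T)|^2-(N+2\kappa)\tau(T^*T)-\tau(yT^*T)-\tau(y'\hat T^*\hat T)$$
\end{enumerate}
\end{definition}

The form $Q$ compares the marks on the two extreme strings.

\begin{lemma}
For $T\in M$ we have:
\begin{enumerate}
\item $\langle TA_1,A_1T\rangle_\tau=\langle TA_m,A_mT\rangle_\tau=\gamma|\tau(T)|^2-\tau(T^*T)/N$.
\item $\langle TA_1,A_1T\rangle_\tau-\langle TA_m,A_1T\rangle_\tau=Q(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The marks being unordered, all the scalar products $\langle a_iT,a_jT\rangle$ are real. Also, we have $\|a_iT\|_\tau^2=\psi_1\tau(T^*T)$ for any $i$.

(1) The marked box $A_1T-TA_1$ is $a_IT$, where $I$ consists of the two leftmost legs. On these legs $C=2N-2E_1$, and capping them gives $\gamma\tau(T)f_{m-1}$. Thus:
$$\|A_1T-TA_1\|_\tau^2=2N\tau(T^*T)-2\gamma|\tau(T)|^2$$
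Expanding the square gives the formula for $A_1$. The proof for $A_m$ is the same.

(2) We use the following identity, valid for any three vectors:
\begin{equation}\label{quad}
\|u+w\|^2=\|u\|^2+\|w\|^2+\|v\|^2+\|u+v+w\|^2-\|u+v\|^2-\|v+w\|^2
\end{equation}
Take $u=a_1T$, $v=a_{[2,m]}T$ and $w=a_{m+1}T$. Then $u+w=A_1T-TA_m$, and by \eqref{cons} we have $u+v+w=-a_{[m+2,2m]}T$. Both $v$ and $u+v+w$ involve $m-1$ legs which carry $f_{m-1}$, so:
$$\|v\|_\tau^2=\|u+v+w\|_\tau^2=\psi_{m-1}\tau(T^*T)$$
By the definition of $y$, we have:
$$\|u+v\|_\tau^2=\psi_m\tau(T^*T)+2\tau(yT^*T)$$

The top of $\rho(T)$ carries $f_{m-1}$ and one more string. So $\rho(T)$ is the sum of $\hat T$ and of a component of type $f_{m-2}$, whose normalized squared norm is $(1-\theta^2)|\tau(T)|^2$. We have $1-\theta^2=d_md_{m-2}/d_{m-1}^2$, and \eqref{rec} gives $\psi_m-\psi_{m-2}=2N\kappa d_{m-1}/d_{m-2}$. Therefore:
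$$\|v+w\|_\tau^2=\psi_m\tau(T^*T)+2\tau(y'\hat T^*\hat T)-2N\kappa\gamma|\tau(T)|^2$$
Substituting in \eqref{quad}, we obtain:
$$\langle TA_m,A_1T\rangle_\tau=(\psi_1+2\kappa)\tau(T^*T)+\tau(yT^*T)+\tau(y'\hat T^*\hat T)-N\kappa\gamma|\tau(T)|^2$$
Subtracting this from (1) gives the result.
\end{proof}

We can now state the inequalities on which the classification rests.

\begin{proposition}
Let $\alpha$ be a simple summand of $f_m$, and let $e_{ij}$ be matrix units for the corresponding block of $M$.
\begin{enumerate}
\item $z_\alpha\leq N\gamma$, and $(\psi_1+\kappa+y_\alpha)^2\leq(\gamma/z_\alpha-1/N)(\psi_m+2y_\alpha)$.
\item $\sum_{ij}Q(e_{ij})\geq0$.
\item $y_\alpha^2\leq(z_\alpha-1)\tau(y^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $n=n_\alpha$ and $\lambda=\lambda_\alpha$, and consider the marked boxes $L_k=\sum_ie_{1i}A_ke_{i1}$. Moving the matrix units around the closed diagram gives:
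$$\langle L_k,L_l\rangle=\sum_{ij}\langle e_{ij}A_k,A_le_{ij}\rangle$$

(1) By Lemma 3.2 (1) we have $\|L_1\|_\tau^2=n^2\lambda(\gamma/z_\alpha-1/N)$, which proves the first assertion. The marked boxes $Ae_{ii}$, $A_1e_{ii}$ and $(A-A_1)e_{ii}$ have normalized squared norms $\lambda\psi(\alpha)$, $\lambda\psi_1$ and $\lambda\psi_{m-1}$, where $\psi(\alpha)=\psi_m+2y_\alpha$. Together with \eqref{cons}, this gives:
$$\langle Ae_{11},L_1\rangle_\tau=\sum_i\langle Ae_{ii},A_1e_{ii}\rangle_\tau=n\lambda(\psi_1+\kappa+y_\alpha)$$
The second assertion is now the Cauchy-Schwarz inequality.

(2) By Lemma 3.2 this sum is equal to $\|L_1-L_m\|_\tau^2/2$.

(3) We have $\lambda y_\alpha=\tau(y(e_{11}-\lambda))$, so $y_\alpha^2\leq(1/\lambda-1)\tau(y^2)$, and $1/\lambda\leq z_\alpha$.
\end{proof}

\section{Reduction to six legs}

In this section we prove that $m=3$. Proposition 3.3 (2) prevents $y$ from being too small, and for $m\geq4$ we will find an incompatible upper bound.

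Let $Z$ be the largest of the numbers $z_\alpha$, let $\eta$ be the largest of the $|y_\alpha|$, and let $\sigma^2$ be the largest value of $\tau(y^2)$, the maxima being taken over both shadings. Since $\dim M\geq2$, Proposition 3.3 gives:
\begin{equation}\label{crude}
2\leq Z\leq N\gamma<N^2,\qquad\eta\leq\sigma\sqrt{Z-1}
\end{equation}

We begin with the lower bound.

\begin{lemma}
We have the following inequality:
$$\eta>\frac1N\left(1+\frac1{N^2}\right)+\frac{N(Z-2)}{2Z}$$
\end{lemma}

\begin{proof}
We have $Q(T)\leq B|\tau(T)|^2-(N+2\kappa-2\eta)\tau(T^*T)$. Applying Proposition 3.3 (2) to a summand with $z_\alpha=Z$, we get:
$$2\eta\geq N+2\kappa-\frac BZ=\left(N+2\kappa-\frac B2\right)+\frac{B(Z-2)}{2Z}$$

Let $r=d_{m-2}/d_{m-1}=N-\gamma$. We have $r\geq N/(N^2-1)$, and \eqref{rec} shows that $\kappa\gamma=(\kappa_{m-1}+\psi_1)r\geq Nr$. Thus $B\geq N+(N^2-1)r\geq2N$.

By \eqref{rec}, the inequality $\kappa_{m+1}\geq\kappa_m$ reads $\kappa(N\gamma-2)\leq\psi_1$. Since $\kappa\geq\kappa_3$, we obtain:
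$$2N+4\kappa-B=N+r+2\kappa-\kappa(N\gamma-2)\geq\frac1N+r+2\kappa>\frac4N\left(1+\frac1{N^2}\right)$$
These two estimates give the result.
\end{proof}

The upper bound comes from the vanishing of the cappings of $y$.

\begin{lemma}
We have the following estimates:
\begin{enumerate}
\item If $m\geq5$, then $\sigma\leq1/2$ and $N\sigma\leq1+1/N^2$.
\item If $m=4$, then $N\sigma\leq\sqrt{Z-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2\Tr(y^2)=\Tr(Cy)=\sum_{ij}\langle A_i,A_jy\rangle$. Each term is the closure of $y$ on the sphere, with two marks. If the first or the last string is unmarked then it caps $y$, and the term vanishes. Only the two equal terms with $\{i,j\}=\{1,m\}$ remain.

We close the first two strings to the left, and the other $m-2$ to the right. Let $\tilde y$ be the box $y$ read from right to left, as a morphism from $2m-4$ strings to $4$ strings. All its cappings vanish, so we can insert Jones-Wenzl projections on both sides:
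\begin{equation}\label{cut}
\Tr(y^2)=|\langle f_4c_2,\tilde yf_{2m-4}c_{m-2}\rangle|
\end{equation}

(1) Here $f_4$ is simple, so $\tilde y\tilde y^*=(\Tr(y^2)/d_4)f_4$. Also, $f_{2m-4}\leq f_{m-4}\otimes f_4\otimes1$ gives $\|f_{2m-4}c_{m-2}\|^2\leq d_{m-4}\nu$. From \eqref{cut} we get $\Tr(y^2)\leq\nu^2d_{m-4}/d_4$.

Set $s=q^{-2}$, so that $N^2=(1+s)^2/s$ and $N^2-4=(1-s)^2/s$. By Lemma 2.4:
$$\sigma^2\leq\frac{\nu s^2}N=s(1-s)^2\,\frac{1+s+s^2}{1+s^2}\leq s(1-s)(1-s^2)$$
This shows that $\sigma^2\leq1/4$. Since $(1-s)(1+s)^2\leq2$, we have as well:
$$N^2\sigma^2\leq(1+s)(1-s^2)^2\leq1+s(1-s)\leq1+\frac2{N^2}$$

(2) Here $\tilde y$ is a rotation of $y$ by two clicks, so it belongs to $W$, and the two marked boxes in \eqref{cut} agree up to sign. Call them $v$. The functional $T\mapsto\langle v,Tv\rangle$ on $M$ is positive, so it has the form $\nu\tau(hT)$, with $h\geq0$ and $\tau(h)=1$.

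Every nonzero projection of $M$ has trace at least $1/Z$, so $h\leq Z$, and $\tau((h-1)^2)\leq Z-1$. Since $\tau(\tilde y)=0$, formula \eqref{cut} gives:
$$d_4\tau(y^2)=\nu|\tau((h-1)\tilde y)|\leq\nu\sqrt{(Z-1)\tau(y^2)}$$
We conclude by using $\nu<d_4/N$.
\end{proof}

\begin{theorem}
We have $m=3$.
\end{theorem}

\begin{proof}
Assume first that $m\geq5$, and set $t=\sqrt{Z-1}$. By \eqref{crude} we have $1\leq t\leq N$, so:
$$\frac{N(Z-2)}{2Z}=\frac{t-1}2\cdot\frac{N(t+1)}{t^2+1}\geq\frac{t-1}2$$
Lemma 4.1 and Lemma 4.2 (1) now give $\eta>\sigma+\sigma(t-1)=\sigma t$, contradicting \eqref{crude}.

Assume now that $m=4$. By \eqref{crude} and Lemma 4.2 (2) we have:
\begin{equation}\label{eta}
\eta\leq(Z-1)/N
\end{equation}
We claim that $2Z\leq N^2$. With $\varepsilon=1/(N^2-2)$, a direct computation gives:
$$N\gamma=N^2-1-\varepsilon,\qquad N(\psi_3-\psi_1)=2(N^2+1+2\varepsilon)$$
Choose $\alpha$ with $z_\alpha=Z$, and set $u=N^2-Z$ and $v=N(\psi_1+\kappa+y_\alpha)$. Proposition 3.3 (1) says that $u\geq1+\varepsilon$, and that:
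$$Zv^2\leq2(u-1-\varepsilon)(N^2+1+2\varepsilon+v)$$

From \eqref{eta} and $N\kappa\geq1$ we get $v\geq u+1$. The function $v^2/(c+v)$ is increasing for $c,v>0$, so we can replace $v$ by $u+1$:
$$Z(u+1)^2\leq2(u-1-\varepsilon)(Z+2u+2+2\varepsilon)\leq2(u-1)(Z+2u+2)$$
In other words, $Z(u^2+3)\leq4(u^2-1)$. If $u\geq4$ this gives $Z<4\leq u$. If $u<4$ it gives $Z<u$ as well, because:
$$u(u^2+3)-4(u^2-1)=u(u-2)^2+4-u>0$$
This proves the claim. Lemma 4.1 now gives $\eta>1/N+(Z-2)/N$, contradicting \eqref{eta}.
\end{proof}

\section{The triple crossing}

We now have $m=3$, and our constants are:
$$\kappa=\frac N{N^2-2},\qquad\gamma=\frac{N(N^2-2)}{N^2-1},\qquad\theta=\frac1{N^2-1},\qquad B=2N$$
The half-turn $\rho^3:M\to M'$ is a trace-preserving $*$-anti-isomorphism, which takes $\alpha$ to $\bar\alpha$, and hence $y$ to $y'$. So the two shadings have the same numerical data.

This case does occur, for $P=P^{U_N}$. The box defined below is then the exchange of the first and third tensor factors, and our goal is to recover its properties in general.

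\begin{definition}
We let $F\in P_3$ be the following self-adjoint box:
$$F=\frac12\left(C_{[1,3]}-C_{[1,2]}-C_{[2,3]}+\psi_1\right)+\frac1N$$
\end{definition}

By polarization we have $\langle A_1S,A_3T\rangle=\Tr(S^*(F-1/N)T)$ for any $S,T\in P_3$.

On $f_3$ we have $F=\kappa+y$. The complement of $f_3$ is the sum of two copies of $X$, and there $F=E_1+E_2-N$. In particular $F$ slides the unmarked cup across a string:
\begin{equation}\label{slide}
F(\cup\otimes1)=1\otimes\cup,\qquad F(1\otimes\cup)=\cup\otimes1
\end{equation}
Expanding $f_3=1-N\theta(E_1+E_2)+\theta(E_1E_2+E_2E_1)$, we obtain:
\begin{equation}\label{expand}
F=y+\kappa(1+E_1E_2+E_2E_1)-\frac2{N^2-2}(E_1+E_2)
\end{equation}
The rotation permutes the diagrams inside each bracket, so the Temperley-Lieb part of $F$ is rotation invariant.

\begin{lemma}
The element $\kappa+\rho(y)\in M'$ has operator norm at most $1$. In particular, we have $\tau(y^2)\leq1-\kappa^2$.
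\end{lemma}

\begin{proof}
By \eqref{expand} this element is $f_3\rho(F-1/N)f_3$. Rotating three parallel strings whose first and third members are marked gives, up to sign, $(1\otimes c_1)(c_1\otimes1)^*$. So for $T=T_1^*T_2$, with $T_1,T_2\in M'$, we have:
$$|\Tr(T^*(\kappa+\rho(y)))|=|\langle T_2(c_1\otimes1),T_1(1\otimes c_1)\rangle|$$

The right partial trace of $T_2^*T_2$ is $(\Tr(T_2^*T_2)/d_2)f_2$, and $\|c_1\|^2=d_2$. It follows that $\|T_2(c_1\otimes1)\|^2\leq\Tr(T_2^*T_2)$, and the same argument applies to $T_1$. By using the polar decomposition of $T$, the above quantity is at most $\Tr|T|$, for any $T\in M'$. This proves the first assertion. The second one follows by taking the $2$-norm.
\end{proof}

Next, we show that $f_3$ has no small summands.

\begin{lemma}
We have $z_\alpha<6$, for any $\alpha$.
\end{lemma}

\begin{proof}
Set $z=z_\alpha$, $\xi=-\kappa-y_\alpha$ and $s=N-\xi$. We have $\psi_1+\kappa+y_\alpha=s-1/N$ and $\psi_3+2y_\alpha=N-1/N+2s$. So Proposition 3.3 (1) reads:
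\begin{equation}\label{first}
z(1+s^2)\leq\frac{N^2-2}{N^2-1}(N^2-1+2Ns)
\end{equation}
Proposition 3.3 (3) and Lemma 5.2 give:
$$1+\xi^2+2\kappa\xi\leq z(1-\kappa^2)=z\,\frac{(N^2-1)(N^2-4)}{(N^2-2)^2}$$
Eliminating $z$, we obtain:
\begin{equation}\label{second}
(1+s^2)\left((N^2-2)(1+\xi^2)+2N\xi\right)\leq(N^2-4)(N^2-1+2Ns)
\end{equation}

We claim that $\xi<7/4$. Assume the contrary, and set $u=s\xi$. We have $Ns=u+s^2$ and $(1+s^2)(1+\xi^2)=N^2+(u-1)^2$. In particular the left side of \eqref{second} exceeds $N^2(N^2-2)$, which forces $s>0$. With these identities, \eqref{second} becomes:
$$(N^2-2)(u^2-4u+6-2s^2)+6+2Ns(u+1)\leq0$$
The factor $u^2-4u+6-2s^2$ is therefore negative, and we can replace $N^2-2$ by $N^2$. Thus:
$$u^2-4u+6<2s^2-\frac{2s(u+1)}N=\frac{2s(s^2-1)}N$$

The left side is positive, so $s>1$. Since $N\geq s+1$, the right side is at most $2s(s-1)$. We conclude that:
$$(\xi^2-2)s^2-(4\xi-2)s+6<0$$
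The discriminant must then be positive, which means that $2\xi^2+4\xi<13$. This fails for $\xi\geq7/4$, and the claim is proved.

We now have $s>0$ and $N<s+7/4$, so \eqref{first} gives:
$$z(1+s^2)\leq N^2-2+2Ns<3s^2+7s+\frac{17}{16}<6(1+s^2)$$
The last inequality holds because $3s^2-7s+79/16$ has no real root.
\end{proof}

\begin{proposition}
We have $\dim M=2$, and $\sum_\alpha y_\alpha\leq-2\kappa$.
\end{proposition}

\begin{proof}
Let $D=\dim M$ and $\Sigma=\sum_\alpha n_\alpha^2y_\alpha$. The elements $e_{ij}/\sqrt{\lambda_\alpha}$ form an orthonormal basis of $M$, so by Proposition 3.3 (2) the form $Q$ has nonnegative trace.

The forms $|\tau(T)|^2$, $\tau(T^*T)$ and $\tau(yT^*T)$ have traces $1$, $D$ and $\Sigma$. For the form $\tau(y'\hat T^*\hat T)$ we use a basis made of the unit and of an orthonormal basis of $W$. The unit contributes $\theta^2\tau(y')=0$, and $\rho:W\to W'$ is unitary. So this form has the same trace as the form $\tau(y'T^*T)$ on $M'$, namely $\Sigma$. We obtain:
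\begin{equation}\label{sum}
2N-D(N+2\kappa)-2\Sigma\geq0
\end{equation}

Let $\zeta\in M$ be the central element with values $z_\alpha$. We have $\tau(\zeta)=D$ and $\tau(\zeta y)=\Sigma$. From $1\leq\zeta\leq6$ we get $\tau((\zeta-D)^2)\leq(6-D)(D-1)\leq6$, because $D$ is an integer. Since $\tau(y)=0$ and $\tau(y^2)\leq1$, it follows that $|\Sigma|\leq\sqrt6$.

If $D\geq3$, then \eqref{sum} gives $-\Sigma\geq N/2+3\kappa>N/2+3/N\geq\sqrt6$, a contradiction. So $D=2$, and \eqref{sum} is the second assertion.
\end{proof}

The remaining parameters are determined by three inequalities, all of which turn out to be equalities.

\begin{theorem}
We have $F^2=1$ and $\rho(F)=F'$.
\end{theorem}

\begin{proof}
Write $M=\mathbb Ce\oplus\mathbb C(1-e)$, where $e$ is a projection on which $y$ takes a value $-t\leq0$. With $\lambda=\tau(e)$, the other value of $y$ is $t\lambda/(1-\lambda)$. Let $e'=\rho^3(e)$. The space $W'$ has dimension $1$, so $\rho(e-\lambda)=\omega(e'-\lambda)$ with $|\omega|=1$, and $\rho(y)=\omega y'$.

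(a) Lemma 5.2 gives $|\kappa-\omega t|\leq1$. So $t\leq1+\kappa$, with equality only if $\omega=1$.

(b) Proposition 5.4 gives $t(1-2\lambda)\geq2\kappa(1-\lambda)$. Together with (a), this shows that $2\lambda\leq1-\kappa$, with equality only if $t=1+\kappa$.

(c) We have $\hat e=\theta\lambda+\omega(e'-\lambda)$ and $\tau(ye)=\tau(y'e')=-t\lambda$. Thus:
$$\tau(y'\hat e^*\hat e)=-t\lambda(1-2\lambda+2\theta\lambda\operatorname{Re}\omega)$$
We now use $Q(e)\geq0$, then (a), and then $(1+\kappa)(1-\theta)=(N+2)/(N+1)$:
\begin{align*}
0\leq Q(e)/\lambda&=2N\lambda-N-2\kappa+2t(1-\lambda+\theta\lambda\operatorname{Re}\omega)\\
&\leq2N\lambda-N-2\kappa+2(1+\kappa)(1-(1-\theta)\lambda)\\
&=2\lambda\,\frac{N^2-2}{N+1}-(N-2)
\end{align*}
This says that $2\lambda\geq(N-2)(N+1)/(N^2-2)=1-\kappa$.

Comparing (b) and (c) gives $2\lambda=1-\kappa$, hence $t=1+\kappa$, hence $\omega=1$. The values of $F=\kappa+y$ on $f_3$ are therefore $-1$ and $1$, and together with \eqref{slide} this gives $F^2=1$. Finally, $\rho(y)=y'$ and \eqref{expand} give $\rho(F)=F'$.
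\end{proof}

\section{Reconstruction of the unitary group}

We still have to find the relations between several copies of $F$, and to show that $F$ generates $P$. Both facts come from the way in which the marks pass through $F$.

Let $F_l\in P_k$ be the box $F$ placed on the strings $l,l+1,l+2$, with the appropriate shading. By polarization in Definition 2.1 (2), there are boxes $\Omega_{ij}=\Omega_{ji}\in P_k$ such that $\langle A_iS,A_jT\rangle=\Tr(S^*\Omega_{ij}T)$. We have $C=\sum_{ij}\Omega_{ij}$, and:
\begin{equation}\label{omega}
\Omega_{ii}=N-\frac1N,\qquad\Omega_{i,i+1}=\frac1N-E_i,\qquad\Omega_{i,i+2}=F_i-\frac1N
\end{equation}

\begin{lemma}
Let $\Pi_k$ be the group of parity-preserving permutations of $\{1,\ldots,k\}$.
\begin{enumerate}
\item We have $A_1F=FA_3$, $A_2F=FA_2$ and $A_3F=FA_1$.
\item There is a unitary representation of $\Pi_k$ in $P_k$, given by $(l,l+2)\mapsto F_l$.
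\item In this representation, $g\Omega_{ij}g^{-1}=\Omega_{g(i)g(j)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Theorem 5.5 all the rotations of $F$ are unitary. So \eqref{trc} gives $\|a_IF\|^2=|I|N^3\psi_1$ for any interval $I$ with at most three legs. Applying \eqref{quad} as in Lemma 3.2, we get:
$$\|A_1F-FA_3\|^2=(1+1+2+2-3-3)N^3\psi_1=0$$
Multiplying by $F$ on both sides gives the third relation, and \eqref{cons} gives the second one.

(2,3) By (1) we have $F_l\Omega_{ij}F_l=\Omega_{g(i)g(j)}$, where $g=(l,l+2)$. In view of \eqref{omega}, this shows that $F_l$ commutes with $F_j$ when $|l-j|\neq2$, and that:
$$F_lF_{l+2}F_l=\Omega_{l,l+4}+\frac1N=F_{l+2}F_lF_{l+2}$$
Together with $F_l^2=1$, these are the Coxeter relations of $\Pi_k$, which is a product of two symmetric groups.
\end{proof}

\begin{proposition}
$N$ is an integer, $N\geq3$, and $P\simeq P^{U_N}$.
\end{proposition}

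\begin{proof}
We draw the elements of $P_k$ with all their $2k$ legs on top. Let $\pi_0$ be the pairing formed by $k$ consecutive cups. Any pairing $\pi$ which joins odd legs to even legs can be written as $\pi=g\pi_0$ with $g\in\Pi_{2k}$, and we set:
$$b_\pi=g(\cup\otimes\ldots\otimes\cup)$$
The stabilizer of $\pi_0$ is generated by the exchanges of two neighboring cups, and \eqref{slide} gives $F_2F_1(\cup\otimes\cup)=\cup\otimes\cup$. So $b_\pi$ is well defined. If $\pi$ is noncrossing it can be obtained from $\pi_0$ by sliding cups, so $b_\pi$ is the usual Temperley-Lieb diagram.

Let $\cup_i$ insert a cup at the positions $i,i+1$. If $g$ maps $\{j,j+1\}$ onto $\{i,i+1\}$, then $g\cup_j=\cup_i\tilde g$, where $\tilde g$ is the permutation induced on the remaining points. Indeed, by \eqref{slide} we can slide both cups to the last position, where the formula is clear. Taking adjoints gives the same rule for caps.

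Given $\pi$ and $i$, we can write $\pi=g\pi_0$ with $g^{-1}\{i,i+1\}$ equal to $\{1,2\}$ or to $\{2,3\}$. It follows that capping $b_\pi$ gives the vector of the capped pairing, with a factor $N$ if a loop is created. The map $\pi\mapsto b_\pi$ is also compatible with juxtaposition, and with insertion inside a cup, and hence with rotation. It is compatible with reflection, because $F$ is self-adjoint and rotation invariant. Thus it respects all the planar operations.

In particular $\langle b_\pi,b_{\pi'}\rangle$ is $N$ raised to the number of loops formed by $\pi$ and $\pi'$. Antisymmetrizing $b_{\pi_0}$ over the odd legs produces a vector of squared norm:
$$k!\,N(N-1)\ldots(N-k+1)$$
This must be nonnegative for all $k$, so $N$ is an integer. The same pairings span $P^{U_N}$, with the same Gram matrices. So the $b_\pi$ span a planar subalgebra $R\subset P$ isomorphic to $P^{U_N}$.

By \eqref{omega} and Lemma 6.1 (3), the box $C=\sum\Omega_{ij}$ on $2k$ strings belongs to $R$. It corresponds to the Casimir operator of $SU_N$, which is given by the same formulae. The kernel of that operator consists of the invariant vectors. So the kernel projection of $C$ is $\sum_bbb^*$, with $b$ ranging over an orthonormal basis of $R_k$.

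Now any $T\in P_k$, drawn with all its legs on top, satisfies $CT=0$, because $\psi(1)=0$. Thus $T=\sum_b\langle b,T\rangle b$ belongs to $R_k$, and $P=R$. Finally $N\neq2$, because $P^{U_2}=TL$.
\end{proof}

We can now drop our standing assumptions, and state the classification.

\begin{theorem}
A $2$-supertransitive subfactor planar algebra $P$, of index $N^2$, satisfies exactly one of the following conditions:
\begin{enumerate}
\item $P$ has property (T).
\item $N\geq2$ and $P=TL$.
\item $N\geq3$ is an integer, and $P\simeq P^{U_N}$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) fails then $N\geq2$, and $P$ has a marking by Theorem 2.3. If moreover $P\neq TL$, Proposition 6.2 gives (3). The cases are exclusive by the comments after Definition 1.2, and because $\dim P_3^{U_N}=6$ for $N\geq3$, whereas $\dim TL_3=5$.
\end{proof}

In particular, a $3$-supertransitive planar algebra is Temperley-Lieb or has property (T), and the number $3$ is optimal. The theorem also recovers the property (T) of the planar algebra of $SU_q(n)$, for $n\geq3$ and $0<q<1$, known from \cite{ara}, \cite{pva}. Indeed, this planar algebra is $2$-supertransitive, and it is neither Temperley-Lieb nor amenable.

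\section{The fourth moment alternative}

Let $G\subset U_N^+$ be a closed quantum subgroup, with $N\geq2$, and let $\chi=\sum u_{ii}$ be its main character. The projective version $PG$ is the quantum group whose coordinates are the elements $u_{ij}u_{kl}^*$. The category $\mathcal C$ associated to $P^G$ is the representation category of $PG$.

This category has property (T) if and only if the discrete dual of $PG$ has central property (T), by \cite[Proposition 6.3]{pva}. The dual is unimodular here, so by \cite{ara} this is equivalent to the usual property (T).

\begin{theorem}
If $\int_G(\chi\chi^*)^2=2$, then exactly one of the following holds:
\begin{enumerate}
\item The dual of $PG$ has property (T).
\item $PG=PU_N^+$.
\item $N\geq3$, and $PG$ is monoidally equivalent to $PU_N$, by an equivalence which preserves $u\otimes\bar u$.
\end{enumerate}
\end{theorem}

\begin{proof}
The integral is the dimension of $P_2^G$, so Theorem 6.3 applies. If $P^G=TL$, then $PG\subset PU_N^+$ have the same intertwiners, and are equal by Tannakian duality \cite{wor}. An isomorphism $P^G\simeq P^{U_N}$ gives the equivalence in (3).
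\end{proof}

When $G$ is a classical group, (1) means that $PG$ is finite, and the other cases mean that $PG=PU_N$. This is Larsen's statement. In general (3) cannot be replaced by an equality, because of the cocycle twists of $U_N$.

There is a similar result for the doubly transitive quantum permutation groups.

\begin{theorem}
Let $G\subset S_n^+$, with $n\geq4$, and assume that $\int_G\chi^2=2$. Then exactly one of the following holds:
\begin{enumerate}
\item The dual of $G$ has property (T).
\item $G=S_n^+$.
\item $n=N^2$ for an integer $N\geq3$, and $G$ is monoidally equivalent to $PU_N$.
\end{enumerate}
\end{theorem}

\begin{proof}
The assumption says that $u$ is the sum of the trivial representation and of a nontrivial irreducible one. By \cite{ba2} the spaces $Fix(u^{\otimes k})$ form a subfactor planar algebra of index $n$, which is $TL$ exactly when $G=S_n^+$, and whose category $\mathcal C$ is the representation category of $G$. It is $2$-supertransitive, so Theorem 6.3 applies.
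\end{proof}

When $G$ contains a large enough Lie group, the first case of Theorem 7.1 and the twists both disappear. Recall that if the exchange of the first and third factors belongs to $End(u\otimes\bar u\otimes u)$, then the coordinates satisfy $ab^*c=cb^*a$. This gives $ab^*cd^*=cd^*ab^*$, so $PG$ is classical, as in \cite{bve}.

\begin{proposition}
Assume $K\subset G\subset U_N^+$, with $K$ a connected simple compact Lie group acting irreducibly. If $\int_G(\chi\chi^*)^2=2$, then $PG=PU_N$ or $PG=PU_N^+$.
\end{proposition}

\begin{proof}
Assume $P^G\neq TL$, and use the marking in Proposition 2.2. The relations in Lemma 6.1 (1) are then equalities of matrices, one for each $h_r$. They show that the product of $F$ with the exchange of the first and third factors commutes with $K\times K\times K$. By irreducibility this product is a nonzero scalar. So $PG$ is a classical subgroup of $PU_N$, and by Proposition 6.2 it has the same intertwiners as $PU_N$.
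\end{proof}

\section{The exceptional groups}

A liberation of $K\subset U_N$ is obtained by retaining some of the invariant tensors of $K$, and dropping the commutativity of the coordinates. These tensors can have arbitrarily high degree. Proposition 7.3 deals with all the choices which produce no new $2$-box, and for the exceptional groups the other choices can be examined by hand.

\begin{theorem}
Let $K\subset U_N$ be one of the compact groups $G_2,F_4,E_6,E_7,E_8$, in its representation of dimension $N=7,26,27,56,248$. If $K\subset G\subset U_N^+$, then $PG$ is either a classical group, or equal to $PU_N^+$.
\end{theorem}

\begin{proof}
We have $P^G\subset P^K$, and by Proposition 7.3 we can assume that $P_2^G\neq TL_2$. We write $V=\mathbb C^N$, and $\mathfrak g\subset M_N(\mathbb C)=V\otimes\bar V$ for the complexified Lie algebra of $K$. The decompositions and Casimir eigenvalues used below are standard, see \cite{cvi}.

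(1) Assume $K=E_6$. Here $V\otimes\bar V=1+78+650$, so $P_2^G=P_2^K$, and $\mathfrak g$ is a representation of $G$. The product and the trace of $M_N(\mathbb C)$ are intertwiners of $G$. Since $\mathfrak g$ has no invariant symmetric cubic form, the product compressed to $\mathfrak g$ is half of the Lie bracket. It follows that $x\otimes y\mapsto\sum_r[x,h_r]\otimes[h_r,y]$ is an intertwiner of $G$, and hence so is the Casimir operator on $\mathfrak g\otimes\mathfrak g$.

Up to scaling, this operator has eigenvalues $0,36,52$ on the symmetric part, and $24,48$ on the antisymmetric part. So the flip of $\mathfrak g\otimes\mathfrak g$ is an intertwiner, and the coefficients of the representation $\mathfrak g$ commute. As $\mathfrak g$ generates the algebra $M_N(\mathbb C)$, these coefficients generate $C(PG)$. Thus $PG$ is classical.

(2) In the other cases we identify $\bar V$ with $V$, by using the invariant bilinear form of $K$. Let $p$ be the projection onto $\mathfrak g$, and let $\ell$ be the projection onto $\mathfrak{so}_N$, or onto $\mathfrak{sp}_N$ if $K=E_7$. Modulo $TL_2$ we have $\rho(\ell)=\ell$, except for $E_7$, where $\rho(\ell)=-\ell$.

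It is enough to show that $\ell\in P_2^G$. Indeed, the flip of $V\otimes V$ then belongs to $P_2^G$ in both shadings, and a product of three flips exchanges the first and third factors.

The representation $V\otimes V$ is multiplicity free. We record a $2$-box modulo $TL_2$ by its eigenvalues on the nontrivial summands, up to a common additive constant. The box $\rho(p)$ is proportional to $\sum h_r\otimes h_r$, and its eigenvalue on a summand $S$ is $(\dim\mathfrak g/N)(1-c_S/2c_V)$, where $c_S,c_V$ are the Casimir eigenvalues. This gives:
$$\begin{array}{c|c|c|c}
K&\text{summands}&\ell&\rho(p)\\
\hline
G_2&14,\ 7,\ 27&(1,1,0)&(0,\ 1,\ -1/3)\\
E_7&133,\ 1463,\ 1539&(1,1,0)&(7/8,\ -1/8,\ 1/24)\\
F_4&52,\ 273,\ 324,\ 26&(1,1,0,0)&(1/2,\ 0,\ -1/6,\ 1)\\
E_8&248,\ 30380,\ 27000,\ 3875&(1,1,0,0)&(1/2,\ 0,\ -1/30,\ 1/5)
\end{array}$$

The algebra $P_2^G$ contains a projection given by a nonconstant vector $e$ of zeros and ones. By taking the complement if needed, we can assume $e_3=0$. If $e=\ell$ we are done. We claim that otherwise the entries of $\rho(e)$ are distinct. Then $\rho(e)$ and $TL_2$ generate $P_2^K$, and we are done as well.

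If $e=p$ or $e=\ell-p$, the claim can be read from the table. This covers $G_2$ and $E_7$, and the case $e_4=0$ for $F_4$ and $E_8$.

Assume finally that $e_4=1$. Modulo constants we can write $e=a\ell+bp+c\rho(p)$, and then $\rho(e)=e+tv$, where $t=c-b$ and $v=p-\rho(p)$. Solving for $b,c$ gives:
\begin{align*}
F_4:&\quad t=9/7+e_2-e_1,\qquad v=(1/2,\ 0,\ 1/6,\ -1)\\
E_8:&\quad t=45/7+e_2-e_1,\qquad v=(1/2,\ 0,\ 1/30,\ -1/5)
\end{align*}
Two entries of $e+tv$ can agree only if $t=1/|v_i-v_j|$ for some $i\neq j$. For $F_4$ these numbers are $2,3,2/3,6,1,6/7$, while $t\in\{2/7,9/7,16/7\}$. For $E_8$ they are $2,15/7,10/7,30,5,30/7$, while $t\in\{38/7,45/7,52/7\}$. This proves the claim.
\end{proof}

\section{Concluding remarks}

Like Larsen's alternative, Theorem 6.3 isolates a rigid class without describing its members. Three questions arise from this:
\begin{enumerate}
\item Infinite depth. The only $2$-supertransitive planar algebras of infinite depth with property (T) that we know are those of $SU_q(n)$. Are there any others? Markings say nothing about the finite depth examples, such as the $7$-supertransitive extended Haagerup planar algebra, see \cite{jo2}.

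\item Fourth moment three. Larsen's alternative has orthogonal and symplectic versions \cite{kat}. A planar version with $\dim P_2=3$ would have to include the Fuss-Catalan algebras \cite{bjo}, so it seems reasonable to begin with the maximal subfactors.

\item Other representations. Proposition 7.3 applies to any irreducible representation of a simple group. Extending Theorem 8.1 to all of them would give a quantum version of Dynkin's classification. The conclusion has to be modified at least for the adjoint representation of $SU_n$, because of the quantum automorphism group of $M_n(\mathbb C)$.
\end{enumerate}

\end{document}
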